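\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ro}{\mathcal{O}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\jx}{\langle \xi\rangle}
\allowdisplaybreaks

\begin{document}

\title[Inhomogeneous Lenard--Balescu Equation]{Global Existence of the Inhomogeneous Lenard--Balescu Equation with Coulomb Potential on the Whole Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
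This article proves global existence, uniqueness and time decay of solutions near a Maxwellian to the spatially inhomogeneous Lenard--Balescu equation on $\R^3$ with the Coulomb potential. The earlier existence theory requires a smooth or screened potential. In the Coulomb case the dielectric function is not bounded away from zero, and the collision kernel grows like the inverse of the Maxwellian. We prove a regularizing estimate for the linearized equation, from the dual of a dissipation space into that space, in norms which control the ratio of the solution to the Maxwellian. It combines a hypoelliptic estimate on velocity shells, the smoothing of the Radon transform and the rotation symmetry. The screened collision term can then be treated as a source.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Lenard--Balescu equation \cite{Balescu,Lenard} is the basic collisional model of a weakly coupled plasma. Unlike the Landau equation, it takes into account that the plasma screens each collision. Solutions close to a Maxwellian have been constructed for smooth or screened potentials \cite{DW,JN}. The open problem is to treat the Coulomb potential, for which the equation was written. This work solves that problem for the spatially inhomogeneous equation on the whole space.

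The approach comes from the work of Deng \cite{Deng} on the non-cutoff Boltzmann equation. One splits the linearized operator as $-A+K$ and shows that the linearized flow maps the dual of the dissipation space into the dissipation space, with a loss only at low spatial frequencies. The quasilinear collision term then becomes a source.

\subsection{Equation}
We consider
\begin{equation}\label{LB}
\partial_tF+v\cdot\nabla_xF=Q(F),\qquad
Q(F)=\nabla\cdot\int_{\R^3}B(v,v-v_*;F)\big(F_*\nabla F-F(\nabla F)_*\big)\,dv_*,
\end{equation}
where $F(t,x,v)$ is the density of particles, $x,v\in\R^3$, $\nabla=\nabla_v$ and $F_*=F(t,x,v_*)$.

\subsection{Collision kernel}
With the physical constants set to one, the Coulomb kernel and the dielectric function are
\[
B=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\frac{\delta(k\cdot(v-v_*))}{|\mathsf D(k,k\cdot v)|^2}\,dk,\qquad
\mathsf D(k,k\cdot v)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot(\nabla F)_*}{k\cdot(v-v_*)-i0}\,dv_*.
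\]
The number $k_0\in(0,\infty)$ is the usual cutoff of close collisions \cite{Strain}, and is arbitrary. There is no cutoff at small $k$.

For $(\omega,u)$ in the cylinder $\Cy=\Sp\times\R$, let $F_\omega(u)=\Ra F(\omega,u)=\int_{\omega^\perp}F(u\omega+y)\,dy$ be the Radon transform. Its adjoint is $\Ra^*\phi(v)=\int_{\Sp}\phi(\omega,\omega\cdot v)\,d\omega$. A prime denotes $\partial_u$, and $Hf(u)=\mathrm{p.v.}\int f(y)(u-y)^{-1}dy$. For $k=|k|\omega$ and $u=\omega\cdot v$, the Plemelj formula gives
\[
\mathsf D=1+|k|^{-2}(p+iq),\qquad p=HF_\omega'(u),\qquad q=\pi F_\omega'(u).
\]
Writing $D_\omega=\omega\cdot\nabla$ and integrating in $|k|$ and $v_*$, we have
\begin{equation}\label{QR}
Q(F)=\nabla\cdot\int_{\Sp}\omega\,J\,\big(F_\omega D_\omega F-F_\omega'F\big)\,d\omega,\qquad
J=J(p,q)=\frac12\int_0^{k_0^2}\frac{s\,ds}{(s+p)^2+q^2}.
\end{equation}

Let $\mu$, $\mu_2$, $\mu_1$ be the standard Gaussian densities in dimensions $3$, $2$, $1$. For $F=\mu$ and large $u$, we have $p\sim-u^{-2}$ while $q$ is exponentially small. This is the effect of weakly damped plasma waves, and it gives $J\approx\ju^{-3}e^{u^2/2}$.

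For this reason the usual perturbation spaces cannot be used. Take $F=\mu(1-\chi(|x|)\chi(|v|-n))$, where $\chi$ is a cutoff function equal to $1$ near $0$. Then $(F-\mu)/\sqrt\mu\to0$ in the Schwartz space as $n\to\infty$. But for $n$ large, $x$ near $0$ and $u$ near $n$, we have $q=-2\pi^2uF(x,u\omega)=0$ and $-k_0^2<p<0$, so that $J=\infty$.

\subsection{Preliminary result}
We therefore set $F=\mu(1+h)$, and define
\[
e=Eh=\int_{\omega^\perp}h(u\omega+y)\mu_2(y)\,dy,\qquad \theta=\frac{e'}{1+e},\qquad \alpha=JF_\omega .
\]
Then $F_\omega=\mu_1(1+e)$ and $e'=ED_\omega h$. By \eqref{QR}, equation \eqref{LB} becomes
\begin{equation}\label{heq}
\partial_th+v\cdot\nabla_xh=(\nabla-v)\cdot\int_{\Sp}\omega\,\alpha\,\big(D_\omega h-\theta(1+h)\big)\,d\omega=:Lh+\Gamma(h).
\end{equation}
Here the linearized operator is $L=-A+K$, with
\[
Ah=-(\nabla-v)\cdot(a\nabla h),\qquad a=\Ra^*(m\,\omega\otimes\omega),\qquad Kh=-\Ra^*\big((\partial_u-u)(me')\big),
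\]
and $m(u)$ is the value of $\alpha$ at $h=0$. By Lemma \ref{dielectric}, $m$ is smooth and even, and
\begin{equation}\label{m}
m\approx\ju^{-3},\qquad |m'|\lesssim\ju^{-4}.
\end{equation}
Let $P$ be the orthogonal projection of $L^2_\mu=L^2(\mu\,dv)$ onto $\mathrm{Span}\{1,v_1,v_2,v_3,|v|^2\}$, and $P^\perp=I-P$. The Gaussian dissipation space $H_a$ has the norm
\[
\|h\|_{H_a}^2=\int_{\R^3}\int_{\Sp}\mu\,m\,\big(|D_\omega h|^2+\ju^2|h|^2\big)\,d\omega dv,
\]
and $H_a^*$ is its dual with respect to $L^2_\mu$. Put
\[
r=\langle v\rangle,\qquad \lambda=\frac{4\pi}{|v|^3}\int_0^{|v|}u^2m(u)\,du,\qquad \Lambda=(r^3\lambda)^{1/2},\qquad \Omega=v\wedge\nabla,
\]
and $Z=(Z_1,\dots,Z_6)=(\Lambda\nabla,\Omega)$. We write $Z_j^*$ for the adjoint of $Z_j$ in $L^2(dv)$.

\smallskip\noindent\emph{Velocity norms.}
We equip $\R^3_v$ with the measure $r^{-2}dv$ and $\Cy$ with $d\omega du$. For $n\ge1$, the $n$-th shell is $\{n-1\le|v|<n\}$ or $\{n-1\le|u|<n\}$. All shells have comparable measure. Let $[f]_n$ be the $L^2$ norm of $f$ on the $n$-th shell, and let $\|f\|_l$ be the $L^2$ norm of $r^lf$ or $\ju^lf$. Thus $\|f\|_l^2\approx\sum n^{2l}[f]_n^2$, and $\|f\|_1$ is the norm of $L^2(dv)$. We also use
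\[
\|f\|_{\infty,l}=\sup_n\sup_{t\ge0}n^l[f]_n,\qquad
\|f\|_{2,l}=\sup_nn^l\Big(\int_0^\infty[f]_n^2\,dt\Big)^{1/2}.
\]

\noindent\emph{Spatial norms.}
For $|s|<3/2$, let $\Hs^s=\dot H^s\cap\dot H^2(\R^3_x)$, with norm $\||\xi|^s\jx^{2-s}\widehat f\|_{L^2}$. Let $\Ro_1,\Ro_2,\Ro_3$ generate the simultaneous rotations of $x$, $v$ and $\omega$. On functions of $(x,v)$ this means $\Ro=x\wedge\nabla_x+\Omega$. For a function $f(x,\mathbf y)$, where $\mathbf y$ is $v$, $(\omega,u)$ or $(\omega,v)$, define
\[
|f|_s(\mathbf y)=\Big(\sum_{|\gamma|\le2}\int_{SO(3)}\|(\Ro^\gamma f)(\cdot,U\mathbf y)\|_{\Hs^s}^2\,dU\Big)^{1/2},
\]
where $\Ro^\gamma$ runs over the products of at most two generators. The norms $\|f\|_{\infty,l;s}$ and $\|f\|_{2,l;s}$ are the above velocity norms of $|f|_s$. For $V=L^2_\mu,H_a,H_a^*$, we write $\|f\|_{V;s}^2=\sum_{|\gamma|\le2}\|\Ro^\gamma f\|^2_{\Hs^s(V)}$.

\smallskip\noindent\emph{The spaces $X_0$, $X$ and $Y$.}
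The letter $W$ runs over $I$, $\partial_{x_i}$, $r^{-1}\partial_{v_i}$. On $\Cy$ it runs over $I$, $\partial_{x_i}$, $\ju^{-1}\partial_u$. Fix
\[
7/6\le\sigma<3/2 .
\]
Initial data are measured by $\|h_0\|_{X_0}=\sum_W\|Wh_0\|_{\infty,1/2;-\sigma}$. Solutions are measured by $\|h\|_X=\E(h)+\D(h)+\M(h)$, where
\begin{gather*}
\E(h)=\sum_W\|Wh\|_{\infty,1/2;1/2},\qquad
\D(h)=\sum_W\big(\|Wh\|_{2,0;5/6}+\|WZh\|_{2,-1;5/6}\big),\\
\M(h)=\sup_{t\ge0}\|h\|_{L^2_\mu;-\sigma}+\Big(\int_0^\infty\|h\|_{H_a;1-\sigma}^2\,dt\Big)^{1/2}.
\end{gather*}
The space $Y$ consists of the sources $S$ with $PS=0$ and finite norm
\[
\|S\|_Y=\Big(\int_0^\infty\|S\|^2_{H_a^*;-\sigma}dt\Big)^{1/2}
+\inf\Big\{\|(S_0,\nabla_xS_0)\|_{2,1;-1/6}+\sum_{j=1}^6\sum_W\|WS_j\|_{2,2;-1/6}\Big\},
\]
where the infimum is over all decompositions $S=S_0+\sum_{j=1}^6Z_j^*S_j$.

\subsection{Main result}
We first record the properties of the splitting.

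\begin{Thm}\label{Thm0}
(1). We have $\lambda\approx r^{-3}\log(1+r)$, $|\nabla\lambda|\lesssim\lambda/r$, $\nabla\cdot(\lambda v)=4\pi m(|v|)$ and
\[
A=\sum_{j=1}^6Z_j^*\eta_jZ_j+\lambda v\cdot\nabla,\qquad
a\nabla f\cdot\nabla f=\sum_{j=1}^6\eta_j|Z_jf|^2\approx r^{-3}|Zf|^2,
\]
where the $\eta_j$ are smooth and radial, and $|\eta_j|+|\nabla\eta_j|\lesssim r^{-3}$.

(2). For $l<1/2$ we have $\|Kh\|_l\lesssim\|h\|_{l-3}$. For every $R\ge0$ and $w>0$,
\begin{equation}\label{Kshell}
\|Kh\|_{L^2(\{R\le|v|\le R+w\},dv)}\lesssim\|h\|_{-2}+w^{1/2}\sum_{n\ge1}n^{-3}[h]_n.
\end{equation}
In particular, $\sup_nn[Kh]_n\lesssim\|h\|_{-2}$.

(3). The operator $L$ is symmetric in $L^2_\mu$, $LP=0$, and $(-Lh,h)_{L^2_\mu}\approx\|P^\perp h\|_{H_a}^2$.
\end{Thm}

The asymptotics of $m$ and $a$ and the coercivity in (3) are due to Strain \cite{Strain}; we include short proofs. The next theorem is the regularizing estimate. It takes the place of \cite[Theorem 1.2]{Deng}.

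\begin{Thm}\label{Thm1}
For $h_0\in X_0$ and $S\in Y$, the problem
\begin{equation}\label{lin}
\partial_th+v\cdot\nabla_xh=Lh+S,\qquad h|_{t=0}=h_0,
\end{equation}
has a unique solution $h\in X$, and $\|h\|_X\lesssim\|h_0\|_{X_0}+\|S\|_Y$.
\end{Thm}

For $h\in X$ and $S\in Y$, all terms of \eqref{lin} are locally square integrable. So the equation holds almost everywhere, and the initial value makes sense.

The mathematical study of the Coulomb Lenard--Balescu operator began with the linearized homogeneous equation. Merchant and Liboff \cite{ML} discussed its spectrum. Strain \cite{Strain} found the exponential growth of the kernel, proved linear decay, and suggested that this growth persists for nonlinear solutions. Duerinckx and Winter \cite{DW} constructed solutions of the nonlinear homogeneous equation for smooth potentials, using Guo's energy method \cite{Guo} and Radon transforms. They point out that for the Coulomb potential even local well-posedness near a Maxwellian is open. Recently, Jung and Nguyen \cite{JN} proved global well-posedness of the inhomogeneous equation in a periodic box, for short-range or screened potentials. Both nonlinear results rely on a dielectric function that does not degenerate near Maxwellians. We know of no earlier existence result for \eqref{LB} with the Coulomb potential and data depending on $x$, even locally in time.

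With Theorem \ref{Thm1} we can solve this problem globally.

\begin{Thm}\label{Thm2}
Let $k_0>0$ and $7/6\le\sigma<3/2$. There exist $\varepsilon_0,\varepsilon_1>0$ such that, for each real $h_0$ with $\|h_0\|_{X_0}\le\varepsilon_0$, equation \eqref{LB} has a unique global solution $F=\mu(1+h)$ with $h|_{t=0}=h_0$ and $\|h\|_X\le\varepsilon_1$. It has the following properties.

(1). $\|h\|_X\lesssim\|h_0\|_{X_0}$, and the map $h_0\mapsto h$ is Lipschitz from $X_0$ to $X$.

(2). The dielectric function $\mathsf D(k,k\cdot v)$ has no zero, and $J\approx\ju^{-3}e^{u^2/2}$ uniformly in $(t,x,\omega,u)$.

(3). If $F|_{t=0}\ge0$, then $F\ge0$.

(4). $\|\mu^{-1/2}(F(t)-\mu)\|_{L^2_vH^2_x}\lesssim(1+t)^{-\sigma/2}\|h_0\|_{X_0}$.
\end{Thm}

\begin{Rem}
The space $X_0$ contains all Schwartz functions, and no moment of $h_0$ has to vanish. The rate in (4) is that of the heat equation with data in $\dot H^{-\sigma}$. The proof uses the rotation invariance of $\R^3_x$, so it does not cover the torus. We do not include a self-consistent electric field.
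\end{Rem}

Let us explain the choice of norms. To control the kernel we need the pointwise bounds $|e|\ll1$ and $|e'|\ll\ju$. Transport makes $\nabla h$ grow linearly in time. The radial diffusion has strength about $r^{-3}$, so it damps spatial frequencies of order one after a time about $r$. Hence a velocity derivative costs a factor $r$, which is exactly what the bound on $e'$ allows. Next, $Kh$ decays only like $r^{-1}$, even for compactly supported $h$. With a supremum over shells, such a source gives $[h]_n\lesssim n^{-1/2}$ and $[\nabla h]_n\lesssim n^{1/2}$. This is just enough for a pointwise bound by the Sobolev inequality in $|v|$. The other five variables are controlled by $\nabla_x$ and $\Ro$, which commute with the equation.

Several tools are borrowed. Absorbing $K$ by a second, weaker norm is the idea of Gualdani, Mischler and Mouhot \cite{GMM} that is used in \cite{Deng}. Lemma \ref{hypo} is a localized form of Bouchut's estimate \cite{Bouchut}, proved by a bounded multiplier as in \cite{HPS}; see \cite{CLN} for the related enhanced dissipation of the Landau equation. We also use Kawashima's compensating function \cite{Kawashima}, commuting vector fields in the manner of Klainerman \cite{Klainerman}, negative Sobolev norms as in \cite{GW}, and Fourier splitting \cite{Schonbek}.

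\subsection{Organization of the article}
Section \ref{sec2} contains the proof of Theorem \ref{Thm0} and the hypoelliptic estimate. Theorem \ref{Thm1} is proved in Section \ref{sec3}. In Section \ref{sec4} we estimate the nonlinear term and prove Theorem \ref{Thm2}. The Appendix, which is independent of these sections, treats the Radon transform, products and the dielectric function.

\subsection{Notations}
We write $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$, and $\widehat f(\xi)$ is the Fourier transform in $x$. The constants $c,C>0$, and those implied in $\lesssim$ and $\approx$, depend only on $k_0$, $\sigma$ and the exponents of the norms. In an expression containing both $\omega$ and $v$, functions on $\Cy$ are evaluated at $u=\omega\cdot v$. Sums over $j$ run from $1$ to $6$ unless stated otherwise. The estimates in $v$ are also applied to functions with values in a Hilbert space, with the same proofs.

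The generators $\Ro_i$ commute with $v\cdot\nabla_x$, $L$, $K$, $E$, $\Ra^*$ and $D_\omega$. Their commutators with the $W$ and the $Z_j$ are constant linear combinations of the $W$ and the $Z_j$ respectively. The integral of $|f|_s^2$ against a rotation invariant measure equals that of $\sum_\gamma\|\Ro^\gamma f\|_{\Hs^s}^2$. Hence the $L^2$ bounds for these operators hold with $|\cdot|_s$ in place of the absolute value.

\section{Hypoelliptic estimate of the linearized Lenard--Balescu operator}\label{sec2}

\subsection{Splitting of the linearized operator}
\begin{proof}[Proof of Theorem \ref{Thm0}]
1. By symmetry, $a=\lambda I+\eta\,(|v|^2I-v\otimes v)$, where
\[
\lambda=2\pi\int_{-1}^1s^2m(s|v|)\,ds,\qquad \eta=\frac{\pi}{|v|^2}\int_{-1}^1(1-3s^2)m(s|v|)\,ds .
\]
Both functions are smooth, since $m$ is even and the last integral vanishes at $v=0$. The claims on $\lambda$ follow from its definition and \eqref{m}. Likewise $|\eta|+|\nabla\eta|\lesssim r^{-3}$, and $|v|^3\eta\to\pi\int_\R m>0$ as $|v|\to\infty$. Take $\eta_j=r^{-3}$ for $j\le3$ and $\eta_j=\eta$ for $j\ge4$. The equivalence in (1) holds for large $v$ by the last limit, and for bounded $v$ because $a$ is positive definite.

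2. Write
\[
Kh=-\Ra^*(\partial_u\phi_1)-\Ra^*\phi_0,\qquad \phi_1=m(e'-ue),\qquad\phi_0=(um)'e.
\]
By \eqref{m} and Lemma \ref{radon}(1), for every $l$,
\[
\|\phi_1\|_{l-1}+\|\phi_0\|_l\lesssim\|h\|_{l-3},\qquad \sum_n[\phi_0]_n\lesssim\sum_nn^{-3}[h]_n.
\]
Now (2) follows from Lemma \ref{radon}(2) and (3). For \eqref{Kshell} we use part (2) of that lemma with $l=1$.

3. Since $E$ is an orthogonal projection in $L^2(\mu_2dy)$,
\[
(-Lh,g)_{L^2_\mu}=\iint\mu\,m\,(I-E)D_\omega h\;(I-E)D_\omega g\,d\omega dv.
\]
So $L$ is symmetric and bounded from $H_a$ to $H_a^*$. If $g=Pg$, then $D_\omega g$ depends only on $(\omega,u)$, whence $LP=0$. It remains to prove the lower bound when $Ph=0$.

If $m$ is replaced by $\mu_1$, the quadratic form becomes that of the Landau--Coulomb operator,
\[
\frac\pi2\iint\frac{\mu\mu_*}{|v-v_*|^3}\big|(v-v_*)\wedge(\nabla h-(\nabla h)_*)\big|^2dvdv_*.
\]
By \cite[Corollary 1 and Lemma 5]{Guo}, this form dominates $\int(r^{-3}|\nabla f|^2+r^{-1}f^2)\,dv$, where $f=\sqrt\mu h$ and $Ph=0$. Since $m\gtrsim\mu_1$,
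\[
(-Lh,h)_{L^2_\mu}\gtrsim\int\mu\,(r^{-3}|\nabla h|^2+r^{-1}h^2)\,dv.
\]
By the Cauchy--Schwarz inequality, $|e'|^2\lesssim\int_{\omega^\perp}|\nabla h|^2\mu_2^{3/2}dy$. Also $m(u)\mu_2^{1/2}(y)\lesssim r^{-3}$ for $v=u\omega+y$. Therefore
\[
\int\mu\,a\nabla h\cdot\nabla h\,dv=(-Lh,h)_{L^2_\mu}+\int_\Cy\mu_1m|e'|^2\,d\omega du\lesssim(-Lh,h)_{L^2_\mu}.
\]
Finally $\int_{\Sp}m\ju^2d\omega\approx r^{-1}+\lambda|v|^2$, and the identity $\int\mu\lambda|v|^2h^2=\int\mu\nabla\cdot(\lambda vh^2)$ gives
\[
\int\mu\lambda|v|^2h^2\,dv\le8\pi\int\mu\,m(|v|)h^2\,dv+4\int\mu\lambda|\nabla h|^2\,dv.
\]
These estimates bound $\|h\|_{H_a}^2$.
\end{proof}

\subsection{Hypoellipticity of \texorpdfstring{$v\cdot\nabla_x+A$}{the local part}}
In this subsection $\|\cdot\|$ is the norm of $L^2(dxdv)$ and $\lambda_R=R^{-3}\log(1+R)$, where $R\ge1$. Consider
\begin{equation}\label{loc}
(\partial_t+v\cdot\nabla_x+A)f=g:=g_0+\sum_jZ_j^*g_j .
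\end{equation}
We assume that $f,\nabla f,g_0,g_j$ are square integrable on bounded time intervals, have bounded spatial frequencies, and are supported in $\{R/8\le r\le8R\}$. Testing with $f$ and using Theorem \ref{Thm0}(1), we get
\begin{equation}\label{energy}
\frac d{dt}\|f\|^2+cR^{-3}\|Zf\|^2\le C\Big(\lambda_R\|f\|^2+\|g_0\|\|f\|+R^3\sum_j\|g_j\|^2\Big).
\end{equation}

\begin{Lem}\label{hypo}
Let $0<\kappa\le1$ and $w=\kappa^{-1/3}$. Suppose in addition that $\widehat f$ is supported in $|\xi|\ge\kappa/2$. Then, uniformly in $T$, $R$ and $\kappa$,
\begin{multline*}
\sup_{t\le T}\|f\|^2+\int_0^T\big(R^{-3}\|Zf\|^2+R^{-1}w^{-2}\|f\|^2\big)dt\\
\lesssim\|f(0)\|^2+\int_0^T\Big(Rw^2\|g_0\|^2+R^3\sum_j\|g_j\|^2+\lambda_R\|f\|^2\Big)dt .
\end{multline*}
\end{Lem}

\begin{proof}
1. Let $\zeta$ be the variable dual to $v$ and $N=R/w$. Take a real $\varphi\in C_c^\infty(\R^3)$ equal to $1$ on the unit ball. Let $M$ be the self-adjoint Fourier multiplier with symbol
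\[
M(\xi,\zeta)=\frac{\kappa\,\xi\cdot\zeta}{N|\xi|^2}\,\varphi(\zeta/N).
\]
For fixed $|\xi|\ge\kappa/2$ it is the convolution with $N^3\Phi_\xi(Nv)$, where the $\Phi_\xi$ form a bounded set of Schwartz functions. Moreover,
\[
\xi\cdot\nabla_\zeta M\ge\frac\kappa N\Big(1-C\frac{|\zeta|^2}{N^2}\Big)=R^{-1}w^{-2}-CR^{-3}|\zeta|^2.
\]
In Fourier variables $v\cdot\nabla_x$ becomes $-\xi\cdot\nabla_\zeta$. Hence
\begin{equation}\label{mult}
\frac d{dt}(Mf,f)+R^{-1}w^{-2}\|f\|^2\le CR^{-3}\|\nabla f\|^2+2\,\mathrm{Re}\,(g-Af,Mf).
\end{equation}

2. The operators $M$ and $[\Omega,M]$ are uniformly bounded Fourier multipliers, and $[\nabla,M]=0$. Thus the $L^2$ norm of $ZMf$ on $\{R/8\le r\le8R\}$ is at most $C(\|Zf\|+\|f\|)$. This controls the source and the second order part of $A$.

For the drift, choose a compactly supported field $b$ which equals $\lambda v$ on $\{R/8\le r\le8R\}$ and satisfies $|\nabla b|\lesssim\lambda_R$. Then
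\[
2\,\mathrm{Re}\,(b\cdot\nabla f,Mf)=([M,b\cdot\nabla]f,f)-((\nabla\cdot b)Mf,f).
\]
The commutator has the kernel
\[
N^4(b(v')-b(v))\cdot(\nabla\Phi_\xi)(N(v-v'))-N^3\Phi_\xi(N(v-v'))\,\nabla\cdot b(v'),
\]
so its norm is $O(\lambda_R)$ by Young's inequality. The right side of \eqref{mult} is therefore at most
\[
C\Big(R^{-3}\|Zf\|^2+\lambda_R\|f\|^2+\|g_0\|\|f\|+R^3\sum_j\|g_j\|^2\Big).
\]
Add a small multiple of \eqref{mult} to \eqref{energy}. Then use $\|g_0\|\|f\|\le\epsilon R^{-1}w^{-2}\|f\|^2+\epsilon^{-1}Rw^2\|g_0\|^2$ with $\epsilon$ small, and integrate in time.
\end{proof}

We shall localize as follows. Suppose $(\partial_t+v\cdot\nabla_x+A)h=G_0+\sum_jZ_j^*G_j$, and let $\chi(v)$ be radial. Since $\Omega\chi=0$, the function $f=\chi h$ solves \eqref{loc} with
\begin{equation}\label{cut}
g_0=\chi G_0+\sum_j(Z_j\chi)G_j+h\big(\nabla\cdot(\lambda\nabla\chi)+\lambda v\cdot\nabla\chi\big),\qquad
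g_j=\chi G_j+2r^{-3}hZ_j\chi .
\end{equation}

\section{Regularizing estimate for linearized equation}\label{sec3}

For $\kappa=2^{-i}$ with $i\ge1$, let $\Delta_\kappa$ be the projection onto the frequencies $\kappa/2<|\xi|\le\kappa$. Let $\Delta_1$ be the projection onto $|\xi|>1/2$.

\begin{proof}[Proof of Theorem \ref{Thm1}]
In steps 1--5 we fix $\kappa$ and regard all functions as functions of $(t,v)$ with values in $\Delta_\kappa L^2_x$. The constants do not depend on $\kappa$. Write $S=S_0+\sum_jZ_j^*S_j$, $w=\kappa^{-1/3}$, and
\begin{gather*}
\mathsf m=\|h_0\|_{L^2_\mu}+\|S\|_{L^2_tH_a^*},\qquad
\mathsf f=\|h_0\|_{\infty,1/2}+\|S_0\|_{2,1}+\sum_j\|S_j\|_{2,2},\qquad
\mathsf g=\kappa^{-1}\mathsf m+\mathsf f .
\end{gather*}
The Gaussian decay of $\mu$ gives $\mathsf m\lesssim\mathsf f$. For $\kappa=1$ we first restrict to bounded frequencies. The estimates do not depend on this restriction, which is then removed by monotone convergence.

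1. \emph{Solvability.} Let $\varpi=r^{-17/4}$, so that $\|h\|_{-9/8}^2=\int\varpi|h|^2dv$. Let $V$ be the space with squared norm $\int\varpi(|h|^2+r^{-3}|Zh|^2)\,dv$. The operator $K$ is bounded on $L^2(\varpi dv)$, and $\lambda r\lesssim\lambda^{1/2}$. So the form of $-L$ in $L^2(\varpi dv)$ is bounded on $V$ and satisfies a G\aa rding inequality.

Replace $v$ in the transport term by $v\mathbf 1_{|v|\le R}$. This term is then bounded and skew-adjoint, and Lions' theorem gives a solution in $L^\infty(0,T;L^2(\varpi dv))\cap L^2(0,T;V)$ with bounds independent of $R$. A weak limit solves \eqref{lin}. Any solution in this class satisfies the energy identities with the weights $\varpi$ and $\mu$. Indeed, we may insert a cutoff $\chi(|v|/R)$, which commutes with the transport, and let $R\to\infty$. In particular the solution is unique.

By local parabolic regularity in $v$, it belongs to $C_tH^1_{\rm loc}\cap L^2(0,T;H^2_{\rm loc})$, because $h_0\in H^1_{\rm loc}$ and $Kh+S\in L^2(0,T;L^2_{\rm loc})$. This justifies the computations below.

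2. \emph{Gaussian weight.} Fix $\xi\ne0$. In this step inner products are those of $L^2_\mu$. Put $f=\widehat h(t,\xi)$, $\widehat\rho=(f,1)$, $v_\xi=v\cdot\xi/|\xi|$ and
\[
I_1=\mathrm{Re}\,(f,iP^\perp v_\xi Pf),\qquad I_2=\mathrm{Re}\,(f,iv_\xi\widehat\rho).
\]
On the range of $P$, the operator $P^\perp v_\xi$ vanishes only on constants. Hence $\|P^\perp v_\xi Pf\|_{L^2_\mu}\gtrsim\|Pf-\widehat\rho\|_{H_a}$. Both functionals involve only finitely many moments of $f$. The transport term $-i|\xi|v_\xi f$ therefore contributes to $\frac d{dt}I_1$ and $\frac d{dt}I_2$ at most
\[
|\xi|\big(-c\|Pf-\widehat\rho\|_{H_a}^2+C\|P^\perp f\|_{H_a}\|f\|_{H_a}\big)
\quad\text{and}\quad
|\xi|\big(-\tfrac12|\widehat\rho|^2+C\|f-\widehat\rho\|_{H_a}^2\big)
\]
respectively. The terms $Lf+\widehat S$ contribute at most $C(\|P^\perp f\|_{H_a}+\|\widehat S\|_{H_a^*})\|f\|_{H_a}$. By Theorem \ref{Thm0}(3) and $PS=0$, we also have
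\[
\frac d{dt}\|f\|_{L^2_\mu}^2+c\|P^\perp f\|_{H_a}^2\le C\|\widehat S\|_{H_a^*}^2.
\]
Choose first $\delta_2$ and then $\delta_1$ small, and set $\F_\xi=\|f\|^2_{L^2_\mu}+\delta_1|\xi|\jx^{-2}(I_1+\delta_2I_2)$. Then $\F_\xi\approx\|f\|_{L^2_\mu}^2$ and
\begin{equation}\label{gauss}
\frac d{dt}\F_\xi+c\,\G_\xi\le C\|\widehat S\|_{H_a^*}^2,\qquad
\G_\xi:=\|P^\perp f\|_{H_a}^2+\frac{|\xi|^2}{\jx^2}\|Pf\|_{H_a}^2 .
\end{equation}

3. \emph{Polynomial weight.} Integration by parts gives
\[
\int\varpi\,hAh\,dv=\int\varpi\,a\nabla h\cdot\nabla h\,dv-\frac12\int|h|^2\,\nabla\cdot(\lambda\nabla\varpi+\lambda v\varpi)\,dv,
\]
and by Theorem \ref{Thm0}(1),
\[
-\tfrac12\nabla\cdot(\lambda\nabla\varpi+\lambda v\varpi)=\varpi\big(\tfrac{17}8\lambda+O(r^{-3})\big).
\]
By Theorem \ref{Thm0}(2),
\[
\Big|\int\varpi\,hKh\,dv\Big|\le\|Kh\|_{3/8}\|h\|_{-21/8}\lesssim\|h\|_{-21/8}^2=\int\varpi r^{-3}|h|^2dv.
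\]
Since $r^3\lambda\to\infty$, the terms of size $r^{-3}$ are absorbed outside a fixed ball. On that ball they are bounded by $C\|h\|_{H_a}^2\lesssim\kappa^{-2}\int\G_\xi\,d\xi$. So for $C_1$ large,
\begin{multline*}
\frac d{dt}\Big(\|h\|_{-9/8}^2+C_1\kappa^{-2}\int\F_\xi\,d\xi\Big)+c\|(h,Zh)\|_{-21/8}^2\\
\lesssim\kappa^{-2}\|S\|_{H_a^*}^2+\|S_0\|_{3/8}^2+\sum_j\|S_j\|_{3/8}^2 .
\end{multline*}
The functional on the left plays the role of the Lyapunov norm of \cite{Deng,GMM}. As $\sum n^{3/4-2}<\infty$, integration in time yields
\begin{equation}\label{inner}
\sup_t\|h\|_{-9/8}^2+\int_0^\infty\|(h,Zh)\|_{-21/8}^2\,dt\lesssim\mathsf g^2 .
\end{equation}

4. \emph{Large velocities.} We claim that
\begin{equation}\label{outer}
\|h\|_{\infty,1/2}+\|Zh\|_{2,-1}+w^{-1}\|h\|_{2,0}+\|Kh\|_{2,1}\lesssim w^{125/64}\,\mathsf g .
\end{equation}
Let $R_*=\lceil C_*w^{9/8}\rceil$. The constant $C_*\ge4$ will be fixed below, and until then the implicit constants do not depend on it. We work on a finite interval $[0,T]$. Let $[f]_{R,w}$ be the norm in $L^2(r^{-2}dv)$ over $\{||v|-R|\le w\}$, and let $\{f\}_{R,w}$ be its $L^2(0,T)$ norm.

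For $R\ge R_*$, take a radial $\chi$ equal to $1$ on $||v|-R|\le w$ and supported in $||v|-R|\le2w$, with $|\nabla\chi|+|\nabla^2\chi|\lesssim w^{-1}$. Apply Lemma \ref{hypo} to $\chi h$, using \eqref{cut} with $G_0=Kh+S_0$ and $G_j=S_j$. The terms of \eqref{cut} which contain the factor $h$ are $O(\lambda_RR|h|/w)$ in $g_0$ and $O(\lambda_R|h|)$ in $g_j$. After division by $R$ and taking square roots, we obtain
\begin{multline}\label{shell}
R^{1/2}\sup_t[h]_{R,w}+R^{-1}\{Zh\}_{R,w}+w^{-1}\{h\}_{R,w}\\
\lesssim w^{3/2}\mathsf f+wR\{Kh\}_{R,2w}+\frac{\log R}{R}\{h\}_{R,2w}.
\end{multline}
Here we used that the support of $\chi$ meets $O(w)$ shells.

Set $\Theta=\sup_{R\ge R_*}\{h\}_{R,w}$. This number is finite. Indeed, for fixed $T$ and $\kappa$, \eqref{inner} and \eqref{Kshell} show that $\{h\}_{R,2w}=O(R^{9/8})$ and $R\{Kh\}_{R,2w}=O(1)$. Two applications of \eqref{shell} then give $\{h\}_{R,w}=O(1)$.

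Split the right side of \eqref{Kshell} at $|v|=R_*$. The Cauchy--Schwarz inequality and $w\le R_*$ give
\[
\|h\|_{-2}+w^{1/2}\sum_nn^{-3}[h]_n\lesssim R_*^{5/8}\|h\|_{-21/8}+\|\mathbf 1_{|v|\ge R_*}h\|_{-2}.
\]
Moreover,
\[
\int_0^T\|\mathbf 1_{|v|\ge R_*}h\|_{-2}^2\,dt\lesssim\sum_{i\ge0}(R_*+iw)^{-4}\Theta^2\lesssim C_*^{-3}w^{-4}\Theta^2 .
\]
Together with \eqref{inner}, these estimates yield, on $[0,T]$,
\begin{equation}\label{Kfar}
w\|Kh\|_{2,1}+wR\{Kh\}_{R,2w}\lesssim wR_*^{5/8}\mathsf g+C_*^{-3/2}w^{-1}\Theta .
\end{equation}
For the last term of \eqref{shell}, we have
\[
\frac{\log R}R\lesssim R^{-8/9}\le C_*^{-8/9}w^{-1},\qquad \{h\}_{R,2w}\lesssim\Theta+R_*^{21/8}\mathsf g .
\]
Take the supremum over $R\ge R_*$ in \eqref{shell}, and fix $C_*$ so large that the terms containing $\Theta$ are absorbed. The left sides of \eqref{shell} and \eqref{Kfar} are then at most
\[
C\big(w^{3/2}+wR_*^{5/8}+w^{-1}R_*^{21/8}\big)\mathsf g\lesssim w^{125/64}\mathsf g .
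\]
On the shells $n\le R_*$, \eqref{inner} bounds the first three terms of \eqref{outer} by $C(R_*^{13/8}+w^{-1}R_*^{21/8})\mathsf g$, which is also $O(w^{125/64}\mathsf g)$. Letting $T\to\infty$ proves \eqref{outer}.

5. \emph{Velocity derivative.} Each $[\partial_{v_i},Z_j]$ is a combination of $Z_1,\dots,Z_6$ with bounded coefficients. Also $[\partial_{v_i},Z_j^*]=[\partial_{v_i},Z_j]^*$ and $\partial_{v_i}=-Z_i^*\Lambda^{-1}$. Differentiating \eqref{lin}, we find $(\partial_t+v\cdot\nabla_x+A)\partial_{v_i}h=G_0+\sum_jZ_j^*G_j$, with
\[
G_0=-\partial_{x_i}h-\partial_{v_i}(\lambda v)\cdot\nabla h,\qquad |G_j|\lesssim r^{-3}|Zh|+\Sigma,
\]
where $\Sigma=|Kh|+|S_0|+\sum_j(|S_j|+|\nabla S_j|)$.

Take a radial $\chi$ with bounded derivatives, equal to $1$ on the $n$-th shell and supported in that shell and its neighbours. By \eqref{cut}, $f=\chi\partial_{v_i}h$ solves \eqref{loc} with
\[
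|g_0|+n\sum_j|g_j|+n^{-1}|f|\lesssim|\nabla_xh|+n^{-1}|Zh|+n\Sigma .
\]
Use \eqref{energy} with $R=n$ and $\|g_0\|\|f\|\le n\|g_0\|^2+n^{-1}\|f\|^2$. Dividing by $n^3$ and integrating in time, we get
\begin{multline}\label{deriv}
\|\nabla h\|_{\infty,-1/2}+\|\nabla Zh\|_{2,-2}\\
\lesssim\|\nabla h_0\|_{\infty,-1/2}+\sum_j\|\nabla S_j\|_{2,1}+\mathsf f
+\|\nabla_xh\|_{2,0}+\|Zh\|_{2,-1}+\|Kh\|_{2,1}.
\end{multline}

6. \emph{Summation.} Now let $\|h_0\|_{X_0}+\|S\|_Y\le1$. The solution operator of step 1 commutes with rotations and with radial Fourier multipliers in $x$. So we can apply the previous steps to $h_\kappa=\langle D_x\rangle^2\Delta_\kappa\Ro^\gamma h$, $|\gamma|\le2$.

Note that $\|\Delta_\kappa f\|_{\Hs^s}\approx\kappa^s\|\langle D_x\rangle^2\Delta_\kappa f\|_{L^2}$. Thus $\mathsf m\lesssim\kappa^\sigma$, and the first three terms on the right of \eqref{deriv} are $O(\kappa^{1/6})$. Since $\sigma\ge7/6$,
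\[
\mathsf g\lesssim\kappa^{1/6},\qquad w^{125/64}\mathsf g\lesssim\kappa^{-1/2+1/64}.
\]
The function $\nabla_xh_\kappa$ satisfies \eqref{outer} with right side $C\kappa\cdot\kappa^{-1/2+1/64}$. For $\kappa<1$ this follows from $|\xi|\le\kappa$. For $\kappa=1$ we apply \eqref{outer} to $\nabla_xh_1$ and use $\mathsf m\lesssim\mathsf f$. As $\kappa w\le1$, \eqref{outer} and \eqref{deriv} give
\[
\sum_W\Big(\kappa^{1/2}\|Wh_\kappa\|_{\infty,1/2}+\kappa^{5/6}\|Wh_\kappa\|_{2,0}+\kappa^{5/6}\|WZh_\kappa\|_{2,-1}\Big)\lesssim\kappa^{1/64}.
\]
Summing over $\kappa$, we obtain a solution with $\E(h)+\D(h)\lesssim1$. Apply \eqref{gauss} to $\Ro^\gamma h$ and integrate against $|\xi|^{-2\sigma}\jx^{4+2\sigma}d\xi dt$. This gives $\M(h)\lesssim1$.

Finally, any solution in $X$, restricted to a bounded annulus of frequencies, belongs to the class of step 1. This proves uniqueness.
\end{proof}

\section{Global existence for Coulomb potential}\label{sec4}

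\subsection{Estimate on the screened coefficients}
Let $\rho=\int\mu h\,dv$ and
\begin{equation}\label{z}
z=(z_0,z_1,z_2,z_3)=\Big(\rho,\ e,\ \ju^{-1}e',\ \ju^2H\partial_u\big(\mu_1(e-\rho)\big)\Big).\end{equation}
With $p_0=H\mu_1'$, we have
\begin{equation}\label{pq}
p=(1+z_0)p_0+\ju^{-2}z_3,\qquad q=\pi\mu_1\big(\ju z_2-u(1+z_1)\big),\qquad\alpha=\mu_1(1+z_1)J(p,q).
\end{equation}
We also use the norm $\E$ for functions on $\Cy$. By Lemma \ref{product}(4), and then Lemma \ref{product}(2),
\begin{equation}\label{alg}
\sup_{t,u}|\psi|_{1/2}\lesssim\E(\psi),\qquad \E(\psi\tilde\psi)\lesssim\E(\psi)\E(\tilde\psi).
\end{equation}

\begin{Lem}\label{coef}
If $\E(h)$ is small enough, then $p+iq\notin(-\infty,0]$ everywhere, and
\begin{equation}\label{psi}
\alpha=(1+\rho)m+\ju^{-3}\psi_1,\qquad
\alpha\theta=\ju^{-2}\psi_2=(1+\rho)me'+\ju^{-2}\psi_3z_2 .
\end{equation}
The maps $h\mapsto\psi_i$ vanish at $h=0$ and are Lipschitz for the norm $\E$.
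\end{Lem}

\begin{proof}
1. Clearly $|\rho|_{1/2}+|\nabla_x\rho|_{1/2}\lesssim\E(h)$. Apply Lemma \ref{radon}(1) to $h$, $\nabla_xh$ and $\nabla h$, and use $e'=\omega\cdot E\nabla h$. This gives
\begin{equation}\label{z12}
\E(z_1)+\E(z_2)\lesssim\E(h),\qquad\sum_W\|Wz_2\|_{2,0;5/6}\lesssim\D(h).
\end{equation}

Let $f=\mu_1(e-\rho)$, so that $\int f\,du=0$ for each $\omega$. If $g$ is one of $f'$, $f''$, $\nabla_xf'$, then $\||g|_{1/2}\|_3\lesssim\E(h)$ by \eqref{z12}, and $\int g\,du=\int ug\,du=0$. Hence
\[
u^3Hg=H(u^3g)+\int_\R y^2g(y)\,dy .
\]
Since $H$ is bounded on $L^2(\R)$, we get $[\,|Hg|_{1/2}]_n\lesssim n^{-3}\E(h)$. Therefore $\E(z_3)\lesssim\E(h)$. By \eqref{alg} and Lemma \ref{product}(1), $\|z\|_{L^\infty}\lesssim\E(h)$, so Lemma \ref{dielectric} applies.

2. The identities \eqref{psi} hold with
\[
\psi_1=\ju^3\big(\alpha-(1+z_0)m\big),\qquad\psi_2=\frac{\ju^3\alpha z_2}{1+z_1},\qquad
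\psi_3=\ju^3\Big(\frac{\alpha}{1+z_1}-(1+z_0)m\Big).
\]
By Lemma \ref{dielectric} and Cauchy's estimates, each $\psi_i$ is a power series $\sum_{|\beta|\ge1}c_\beta(u)z^\beta$ with $|c_\beta|+|c_\beta'|\le C^{|\beta|}$. If $z^\beta$ is a power of $z_0$ alone, this bound has the additional factor $\ju^{-1}$. By step 1, \eqref{alg} and Lemma \ref{product}(2), the term $c_\beta z^\beta$ is a $|\beta|$-linear function of $h$, with norm at most $C^{|\beta|}$ for $\E$. So the series converges and is Lipschitz on a small ball.
\end{proof}

\subsection{Estimate on nonlinear term \texorpdfstring{$\Gamma$}{Gamma}}

\begin{Thm}\label{nonlin}
If $\E(h)$ and $\E(\tilde h)$ are small enough, then
\begin{equation}\label{lip}
\|\Gamma(h)-\Gamma(\tilde h)\|_Y\lesssim(\|h\|_X+\|\tilde h\|_X)\|h-\tilde h\|_X .
\end{equation}
Moreover, for $-1/2<s<3/2$ and almost every $t$,
\begin{equation}\label{gaussN}
\|\Gamma(h)\|_{H_a^*;s-1}\lesssim\E(h)\|h\|_{H_a;s}.
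\end{equation}
\end{Thm}

\begin{proof}
We write $\Gamma$ in two ways, each bilinear in $(\rho,\psi_1,\psi_2,\psi_3)$ and $h$, and estimate these bilinear maps for independent arguments. Put
\[
\mathsf c_0=\sum_{i=1}^3\E(\psi_i)+\sup_t|(\rho,\nabla_x\rho)|_{1/2},\qquad
\mathsf c=\mathsf c_0+\big\||(\rho,\nabla_x\rho)|_{5/6}\big\|_{L^2_t}.
\]
The last term is at most $C\D(h)$. By Lemma \ref{coef}, the coefficients measured by $\mathsf c$ are Lipschitz functions of $h\in X$ vanishing at $0$. So \eqref{lip} follows once each part of the norm of $Y$ is bounded by $C\mathsf c\|h\|_X$.

1. Since $\theta(1+h)=e'+\theta(h-e)$, we have $(\Gamma(h),\varphi)_{L^2_\mu}=-\iint\mu\,\Phi\,D_\omega\varphi\,d\omega dv$, where
\[
\Phi=(\rho m+\ju^{-3}\psi_1)(I-E)D_\omega h-\ju^{-2}\psi_2(I-E)h .
\]
As $E\Phi=0$, we get $P\Gamma(h)=0$. By \eqref{alg} and Lemma \ref{product}(2),
\[
|\Phi|_{s-1}\lesssim\mathsf c_0\,m\,\big(|(I-E)D_\omega h|_s+\ju|(I-E)h|_s\big).
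\]
Hence
\[
\|\Gamma(h)\|_{H_a^*;s-1}^2\le\iint\mu\,m^{-1}|\Phi|^2_{s-1}d\omega dv\lesssim\mathsf c_0^2\|h\|^2_{H_a;s}.
\]
This proves \eqref{gaussN}. With $s=1-\sigma$, it bounds the first part of the norm of $Y$.

For the second part, \eqref{psi} gives $\Gamma=\rho Lh+\Gamma_1+\Gamma_2$, where
\begin{align*}
\Gamma_1&=(\nabla-v)\cdot\int_{\Sp}\omega\big(\ju^{-3}\psi_1D_\omega h-\ju^{-2}\psi_2h\big)d\omega,\\
\Gamma_2&=-\Ra^*\big((\partial_u-u)(\ju^{-2}\psi_3z_2)\big).
\end{align*}
All the products below are estimated by $|fg|_{-1/6}\lesssim|f|_{1/2}|g|_{5/6}$.

2. By Theorem \ref{Thm0}(1), $\rho Lh=S_0+\sum_jZ_j^*S_j$ with
\[
S_0=\rho Kh+4\pi m(|v|)\rho h,\qquad S_j=-\rho\eta_jZ_jh+\mathbf 1_{j\le3}\,\Lambda r^{-3}v_j\rho h .
\]
In the last term we have $r^2\Lambda r^{-3}|v|\lesssim r^{1/2}$. There we put $|(\rho,\nabla_x\rho)|_{5/6}$ in $L^2_t$ and obtain the bound $C\mathsf c\,\E(h)$. In the other terms we put $|(\rho,\nabla_x\rho)|_{1/2}$ in $L^\infty_t$. Theorem \ref{Thm0}(2) implies $\|Kh\|_{2,1}\lesssim\|h\|_{2,0}$, so they are bounded by $C\mathsf c\,\D(h)$.

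3. The identity $r^2\nabla=\nabla+v(v\cdot\nabla)-v\wedge\Omega$ shows that $D_\omega$ is a finite sum of operators
\[
\ju\,b_1(\omega,u)\,b_2(v)\,r^{-1}Z_j .
\]
Here $b_1$ is $\omega_i/\ju$ or $u/\ju$, and $b_2$ is $1/(r\Lambda)$, $v_i/(r\Lambda)$ or $\pm v_i/r$. Below, $b_1$ and $b_2$ also stand for products of such functions. They are bounded together with all the derivatives that occur. Insert this expression twice in
\[
\int\Gamma_1\varphi\,dv=-\iint(D_\omega\varphi+u\varphi)\big(\ju^{-3}\psi_1D_\omega h-\ju^{-2}\psi_2h\big)\,d\omega dv .
\]
We find that $\Gamma_1$ is a finite sum of terms $r^{-1}bg$ and $Z_j^*(r^{-2}bg)$, where
\[
g\in\{h,\,r^{-1}Z_1h,\dots,r^{-1}Z_6h\},\qquad b=\pm b_2\,r\,\Ra^*(\ju^{-1}b_1\psi_i),\quad i=1,2.
\]
We have $\partial_{v_i}\Ra^*\phi=\Ra^*(\omega_i\phi')$, and $r^{-1}\le\ju^{-1}$ for $|u|\le|v|$. So Lemma \ref{product}(3) gives
\[
\sum_W|Wb|_{1/2}\lesssim\frac r{|v|}\int_{|u|\le|v|}\ju^{-1}\sum_W|W\psi_i|_{1/2}\,du\lesssim\frac r{|v|}\,\mathsf c\sum_nn^{-3/2}.
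\]
For $b$ itself and $|v|\le1$ we use \eqref{alg} in the integral. Thus $|b|_{1/2}\lesssim\mathsf c$ everywhere, and
\[
|W(bg)|_{-1/6}\lesssim\mathsf c\Big(|Wg|_{5/6}+\frac r{|v|}|g|_{5/6}\Big).
\]
On the first shell we apply Hardy's inequality $[\,|v|^{-1}g]_1\lesssim[g]_1+[\nabla g]_1$. We conclude that $\sum_W\|W(bg)\|_{2,0;-1/6}\lesssim\mathsf c\,\D(h)$. This is the required bound for $\Gamma_1$.

4. We put all of $\Gamma_2$ into $S_0$. Let $y_n(t)=\sum_W[\,|Wz_2|_{5/6}]_n$, so that $\|y_n\|_{L^2_t}\lesssim\D(h)$ by \eqref{z12}. On the $n$-th shell,
\[
\sup|z_2|_{5/6}\lesssim n^{1/2}y_n,\qquad\sup|\psi_3|_{1/2}\lesssim\mathsf c,\qquad[\,|W\psi_3|_{1/2}]_n\lesssim n^{-1/2}\mathsf c .
\]
Let $\phi$ be $\psi_3z_2$ or $\nabla_x(\psi_3z_2)$. On this shell, $|\phi|_{-1/6}$ has $L^2$ norm $O(\mathsf cy_n)$ and $L^1$ norm $O(\mathsf cn^{-1/2}y_n)$. By Lemma \ref{radon}(2) with $l=1$ and Lemma \ref{radon}(3),
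\[
\sup_nn[\,|(\Gamma_2,\nabla_x\Gamma_2)|_{-1/6}]_n\lesssim\mathsf c\sum_n(n^{-2}+n^{-3/2})y_n .
\]
The right side has $L^2_t$ norm $O(\mathsf c\,\D(h))$, and the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
\begin{proof}
1. For $\|g\|_X\le\varepsilon_1$, let $\mathcal Tg$ be the solution of \eqref{lin} with $S=\Gamma(g)$. By Theorems \ref{Thm1} and \ref{nonlin},
\[
\|\mathcal Tg\|_X\le C\|h_0\|_{X_0}+C\varepsilon_1\|g\|_X,\qquad
\|\mathcal Tg-\mathcal T\tilde g\|_X\le C\varepsilon_1\|g-\tilde g\|_X .
\]
Choose $\varepsilon_1$ and then $\varepsilon_0$ small. Then $\mathcal T$ is a contraction of the closed ball of radius $\varepsilon_1$ in $X$. Its fixed points are exactly the solutions of \eqref{heq} in this ball with initial value $h_0$. The same estimates, applied to the difference of two solutions, give (1).

Lemma \ref{coef} shows that $\mathsf D\ne0$, $\alpha\approx m$ and $F_\omega\approx\mu_1$. This proves (2). In particular the integrals defining $Q(F)$ converge, and $F$ solves \eqref{LB}.

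2. By Lemma \ref{product}(1) and (4), $|h|\le C\varepsilon_1<1$ for $|v|\ge1/2$. So $f=\min\{1+h,0\}$ is supported in $|v|\le1/2$, and $|f|\le|h|$. Since $\M(h)<\infty$, both $h$ and $f$ belong to $L^2_{t,x}H_a$, and the right side of \eqref{heq} belongs to $L^2_{t,x}H_a^*$. We can therefore test \eqref{heq} with $\mu f$:
\[
\frac12\frac d{dt}\iint\mu f^2\,dvdx=-\iiint\mu\,\alpha\big(|D_\omega f|^2-\theta fD_\omega f\big)\,d\omega dvdx
\le\frac14\iiint\mu\,\alpha\theta^2f^2\,d\omega dvdx .
\]
The function $\alpha\theta^2$ is bounded, so Gronwall's inequality proves (3).

3. Apply \eqref{gauss} to $\Ro^\gamma h$, integrate against $\jx^4d\xi$ and sum over $|\gamma|\le2$. Denote the resulting functionals by $\F(t)$ and $\G(t)$. Then $\F\approx\|h\|^2_{L^2_\mu;0}$ and $\G\gtrsim\|h\|_{H_a;1}^2$. By \eqref{gaussN} with $s=1$, the source is absorbed when $\varepsilon_1$ is small, and
\[
\frac d{dt}\F+c\,\G\le0.
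\]
Let $0<\tau\le1$. Since $\|f\|_{H_a}^2\gtrsim\int\mu r^{-1}|f|^2dv$, the region $\{|\xi|^2\ge\tau,\ r\le1/\tau\}$ contributes at most $C\tau^{-1}\G$ to $\|h\|^2_{L^2_\mu;0}$. The region $\{|\xi|^2\ge\tau,\ r>1/\tau\}$ contributes at most $C\tau^{-1/2}e^{-c/\tau^2}\E(h)^2$. The region $\{|\xi|^2<\tau\}$ contributes at most $C\tau^\sigma\M(h)^2$. Hence, for some $c_1>0$,
\[
\frac d{dt}\F+c_1\tau\F\le C\tau^{1+\sigma}\|h_0\|_{X_0}^2 .
\]
Take $t_0=2/c_1$ and $\tau=t_0/(t+t_0)$. Then
\[
\frac d{dt}\big((t+t_0)^2\F\big)\lesssim(t+t_0)^{1-\sigma}\|h_0\|_{X_0}^2.
\]
Since $\sigma<2$, integration gives (4).
\end{proof}

\section{Appendix}

\subsection{Radon transform}

\begin{Lem}\label{radon}
(1). $[Eh]_n+[\ju^{-1}\partial_uEh]_n\lesssim\sum_{i\ge n}2^{n-i}[h]_i$. Thus $E$ and $\ju^{-1}\partial_uE$ are bounded for all the norms $\|\cdot\|_l$, $\|\cdot\|_{2,l}$ and $\|\cdot\|_{\infty,l}$.

(2). $\|\Ra^*\partial_u\phi\|_l\lesssim\|\phi\|_{l-1}$ for $l\le1$.

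(3). $\|\Ra^*\phi\|_l\lesssim\|\phi\|_l$ for $l<1/2$, and
\[
\|\Ra^*\phi\|_{L^2(\{R\le|v|\le R+w\},dv)}\lesssim w^{1/2}\int_\R\|\phi(\cdot,u)\|_{L^2(\Sp)}\,du .
\]
\end{Lem}

\begin{proof}
1. The Fourier transform of $\Ra f(\omega,\cdot)$ is the restriction of that of $f$ to the line $\R\omega$. This gives the classical identity
\begin{equation}\label{planch}
\|\partial_u\Ra f\|^2_{L^2(\Cy)}=8\pi^2\|f\|^2_{L^2(dv)}.
\end{equation}
Apply it to $f=\mu h\mathbf 1_{|v|^2>i}$. For $u^2>i$ we have $\partial_u\Ra f=\mu_1(e'-ue)$, and so
\[
\int_{i<u^2<i+1}|e'-ue|^2d\omega du\lesssim\int_{|v|^2>i}\exp(i-|v|^2)|h|^2dv .
\]
Next, $|e|^2\le E|h|^2$, whence
\[
\int_{\Sp}|e|^2d\omega\le\int_{|v|>|u|}\exp\Big(\frac{u^2-|v|^2}2\Big)\frac{|h|^2}{|v|}\,dv .
\]
Sum the first inequality over the integers $(n-1)^2\le i<n^2$. Integrate the second over $n-1\le|u|<n$, using $\int_0^R\exp(u^2/2)\,du\lesssim R\langle R\rangle^{-2}\exp(R^2/2)$ with $R=\min\{n,|v|\}$. We obtain
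\[
[e]_n^2+n^{-2}[e']_n^2\lesssim n^{-2}\int_{|v|\ge n-1}\exp\big(-\tfrac12(|v|^2-n^2)_+\big)|h|^2dv\lesssim\sum_{i\ge n}4^{n-i}[h]_i^2 .
\]

2. The case $l=1$ is dual to \eqref{planch}. In the ball $|v|<R$, the function $\Ra^*\partial_u\phi$ depends only on the values of $\phi$ in $|u|<R$. Thus
\[
\int_{|v|<R}|\Ra^*\partial_u\phi|^2dv\lesssim\int_{|u|<R}|\phi|^2d\omega du .
\]
For $l<1$, integrate this in $R$ against the measure $-d\langle R\rangle^{2l-2}$.

3. Averaging over circles of a fixed radius is a contraction of $L^2(\Sp)$. Therefore
\[
\|\Ra^*\phi(R\,\cdot)\|_{L^2(\Sp)}\le\frac{2\pi}R\int_{-R}^R\|\phi(\cdot,u)\|_{L^2(\Sp)}du .
\]
The second estimate of (3) follows at once. The first follows from Hardy's inequality
\[
\int_0^\infty\langle R\rangle^{2l-2}\Big(\int_0^Rg\Big)^2dR\lesssim\int_0^\infty\ju^{2l}g^2du,\qquad l<1/2.\qedhere
\]
\end{proof}

\subsection{Product estimates}

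\begin{Lem}\label{product}
(1). $\|f(\cdot,\mathbf y)\|_{L^\infty_x}\lesssim|f|_s(\mathbf y)$, and $|f|_s$ is nonincreasing in $s$.

(2). $|fg|_{s-1}\lesssim|f|_{1/2}|g|_s$ for $-1/2<s<3/2$. In particular, $|fg|_{1/2}\lesssim|f|_{1/2}|g|_{1/2}$.

(3). For a function $\phi$ on $\R^3_x\times\Cy$, we have $|\Ra^*\phi|_s(v)\le2\pi|v|^{-1}\int_{|u|\le|v|}|\phi|_s\,du$.

(4). On the $n$-th shell of $\Cy$, and on the part $|v|\ge1/2$ of the $n$-th shell of $\R^3$,
\[
\sup|f|_s\lesssim n^{1/2}\sum_W[\,|Wf|_s]_n .
\]
\end{Lem}

\begin{proof}
For $|s|<3/2$, the Cauchy--Schwarz inequality gives $\|\widehat f\|_{L^1}\lesssim\|f\|_{\Hs^s}$. Consequently $\|fg\|_{\dot H^2}\lesssim\|f\|_{\Hs^{1/2}}\|g\|_{\Hs^s}$. The classical product law on $\R^3$ \cite[Corollary 2.55]{BCD} states that
\[
\|fg\|_{\dot H^{s_1+s_2-3/2}}\lesssim\|f\|_{\dot H^{s_1}}\|g\|_{\dot H^{s_2}}\qquad\text{if } s_1,s_2<3/2\text{ and }s_1+s_2>0.
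\]
So the product maps $\Hs^{1/2}\times\Hs^s$ into $\Hs^{s-1}$ for $-1/2<s<3/2$.

The norm of $\Hs^s$ is rotation invariant. Hence $|f|_s(\mathbf y)$ is the norm of $U\mapsto f(U\cdot,U\mathbf y)$ in $H^2(SO(3);\Hs^s)$. Since $SO(3)$ has dimension three, $H^2\subset L^\infty\cap W^{1,4}$. With Leibniz' rule this proves (1) and (2).

The function $|\phi|_s$ does not depend on $\omega$, so (3) is Minkowski's inequality.

In (4), $g=|f|_s$ is a function of the single variable $u$ or $|v|$, and $|g'|\lesssim n\sum_W|Wf|_s$. It remains to use $\sup g^2\lesssim\int(g^2+g|g'|)$ on intervals of length comparable to one.
\end{proof}

\subsection{The dielectric function}
Here we regard $\alpha$ as the function of $(u,z)\in\R\times\R^4$ given by \eqref{pq}, so that $m(u)=\alpha(u,0)$. For $z=0$ the computation below is that of \cite{Strain}.

\begin{Lem}\label{dielectric}
There is $\delta>0$ with the following properties. For real $z$ with $\max|z_i|\le\delta$, we have $p+iq\notin(-\infty,0]$. The function $\alpha$ is smooth in $u$ and extends holomorphically to complex $z$ with $\max|z_i|\le\delta$. On this set,
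\[
|\alpha|+\ju|\partial_u\alpha|\lesssim\ju^{-3},\qquad
\sum_{i=0}^1\big|\partial_u^i\big(\alpha(u,z_0,0,0,0)-(1+z_0)m(u)\big)\big|\lesssim\ju^{-4}.
\]
Moreover, $m$ is even and $m\approx\ju^{-3}$.
\end{Lem}

\begin{proof}
1. The function $p_0=H\mu_1'$ is smooth and even, with $p_0(0)=1$. Expanding $(u-y)^{-1}$ in powers of $y/u$ gives $p_0=-u^{-2}+O(u^{-4})$ and $p_0'=O(|u|^{-3})$ at infinity. So for $u_0$ large, $\delta$ small, $|u|\ge u_0$ and complex $z$,
\begin{equation}\label{regime}
|u^2p+1|\le\tfrac14,\qquad|p|\le k_0^2/8,\qquad0<|q|\le|p|/4 .
\end{equation}
For real $z$ we then have $-k_0^2<p<0$ and $q\ne0$. Computing the integral in \eqref{QR} gives $J=-\pi p/(2|q|)+J_1$, where
\[
J_1=\frac14\log\frac{(k_0^2+p)^2+q^2}{p^2+q^2}+\frac p{2q}\Big(\arctan\frac q{k_0^2+p}-\arctan\frac qp\Big).
\]
By \eqref{pq},
\[
\alpha=-\frac{(1+z_0)p_0+\ju^{-2}z_3}{2|u|}\Big(1-\frac{\ju z_2}{u(1+z_1)}\Big)^{-1}+\mu_1(1+z_1)J_1 .
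\]
By \eqref{regime}, both terms are holomorphic in $z$, and $J_1$ and $\partial_uJ_1$ grow at most polynomially in $u$. So the last term and its derivative decay rapidly. The first term is $O(|u|^{-3})$, with derivative $O(u^{-4})$. It equals $-(1+z_0)p_0/(2|u|)$ when $z_1=z_2=z_3=0$. This proves all the claims for $|u|\ge u_0$.

2. For $z=0$, we have $q=-\pi u\mu_1$. This vanishes only at $u=0$, where $p=1$. So for $|u|\le u_0+1$, the number $p+iq$ stays at a positive distance from $(-\infty,0]$. After decreasing $\delta$, the same is true of $p\pm iq$ for complex $z$. The integral defining $J$ is then smooth in $u$, holomorphic in $z$, and positive for real $z$. The estimates for $|u|\le u_0$ follow by compactness. Finally $m$ is even, because at $z=0$ both $p$ and $q^2$ are even.
\end{proof}

\end{document}
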